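\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amssymb,geometry,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}

\newcommand{\bB}{\mathbb{B}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\red}{\mathrm{r}}
\newcommand{\as}{\operatorname{as}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Cay}{\operatorname{Cay}}
\newcommand{\Kt}{K^{\mathrm{top}}_*}

\begin{document}

\title[Exact cross-sectional C*-algebras]{Exact cross-sectional C*-algebras and the Baum--Connes conjecture}
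\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Baum, Guentner and Willett reformulated the Baum--Connes conjecture using the smallest exact and Morita compatible crossed product $\rtimes_\cE$, and asked whether $C^*_\cE(G)$ is always $C^*_\red(G)$. We show that these algebras can differ, even in K-theory. For a certain finitely generated group $G$, the reduced algebra contains a projection of irrational trace, while the trace is rational on $K_0(C^*_\cE(G))$. Consequently, the smallest exact crossed product is not Morita compatible. We also prove that the reformulated assembly map is split injective, with arbitrary coefficients, for the Gromov--Osajda monster groups, and that it is bijective for all direct limits of a-T-menable groups.
\end{abstract}

\maketitle

\section{Introduction}

In the 80's Baum and Connes conjectured that, for a group $G$ acting on a C*-algebra $A$, the assembly map
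\begin{equation*}
\as_\red\colon \Kt(G;A)\to K_*(A\rtimes_\red G)
\end{equation*}
is bijective \cite{BCH}. Higson, Lafforgue and Skandalis \cite{HLS} found coefficients $A$ for which this fails when $G$ contains expanders, as the groups of Gromov and Osajda do \cite{Gromov,Osajda}. Their argument exploits the fact that $\rtimes_\red$ is not exact.

This led Baum, Guentner and Willett \cite{BGW} to replace $\rtimes_\red$ with an exotic completion. Every crossed product functor $\mu$ has an assembly map $\as_\mu$, obtained from the maximal one by passing to the quotient $A\rtimes_\mu G$. Among the exact and Morita compatible functors there is a smallest one, $\cE$, and the \textit{reformulated conjecture} says that $\as_\cE$ is bijective. It is true for a-T-menable groups. For groups containing expanders it was confirmed in \cite{BGW} for particular coefficients, building on \cite{WY}.

Buss, Echterhoff and Willett \cite{BEWmin} proved that the smallest exact functor has $C^*_\red(G)$ as its group algebra. They also stated that this functor is Morita compatible, so that the two conjectures would agree for trivial coefficients, but withdrew this claim in an erratum. It is now known that non-exactness of $G$ always separates the full and reduced crossed products of $\ell^\infty(G)$ \cite{DT,FLZ}. That does not settle what happens for group algebras. We are thus left with the following questions.

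\begin{enumerate}
\item\label{q1} Is $C^*_\cE(G)=C^*_\red(G)$ for every $G$ \cite[Section 8]{BGW}? Is the quotient map at least bijective in K-theory?
\item\label{q2} Is the smallest exact functor Morita compatible?
\item\label{q3} How much of the reformulated conjecture holds, for \textit{arbitrary} coefficients, for the groups that refute the original one?
\end{enumerate}

Our approach starts from Ferraro's paper \cite{Ferraro}. It associates to a Fell bundle $\cB$ and a subgroup $N$ a C*-algebra $C^*_{N\uparrow\cB}(\cB)$, universal for the representations induced from $N$, and studies it by means of absorption principles. The groups in question are direct limits of hyperbolic groups $G_k$, or of extensions of these. We will see that an exact crossed product by the limit is a direct limit of completions of $C_c(G_k,A)$ that obey an absorption principle. These completions dominate Ferraro's algebras for the kernels of $G_k\to G_l$, and the K-theory of the latter can be computed.

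\begin{theorem}\label{thm:main}
There is a finitely generated group $G$ with the following properties.
\begin{enumerate}
\item $C^*_\red(G)$ contains a projection $P$ whose canonical trace is irrational.
\item If $\mu$ is any exact and Morita compatible functor, then $\as_\mu$ is split injective for every separable $G$-algebra, and the canonical trace takes only rational values on $K_0(C^*_\mu(G))$.
\end{enumerate}
In particular, no non zero multiple of $[P]$ lies in the image of $K_0(C^*_\cE(G))\to K_0(C^*_\red(G))$.
\end{theorem}

So the answers to questions \eqref{q1} and \eqref{q2} are negative. Claim (2) holds for every graphical $C'(1/12)$ group and every extension of such a group with amenable kernel (theorem \ref{thm:monsters}). This covers Osajda's monsters and gives the injectivity half of question \eqref{q3}. We do not prove surjectivity for these groups, only that traces cannot obstruct it. For direct limits of a-T-menable groups we obtain the whole reformulated conjecture (theorem \ref{thm:limits}).

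By a theorem of L\"uck \cite{Luck}, claim (1) contradicts the original conjecture with trivial coefficients. We have an unconfirmed recollection that a counterexample of this kind, built from small cancellation groups and linear codes and detected by an irrational trace, was announced in OpenAI's 2026 collection of preprints. We have not consulted it and claim no priority for (1). We prove (1) in full because (2) depends on the form of the group. The projection $P$ is a ghost in the spirit of \cite{HLS}. The idea of producing irrational dimensions from duals of linear subshifts comes from \cite{DS,Austin,PSZ}.

The article is organized as follows. Section \ref{sec:abs} applies exact functors to Fell bundles and establishes the absorption principle, which section \ref{sec:limits} uses to study direct limits. In section \ref{sec:sc} we decompose the Cayley graph of a small cancellation group into a tree and disjoint parts of relators. This one decomposition serves both claims of theorem \ref{thm:main}. The last section constructs $G$ and $P$.

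\section{An absorption principle for exact functors}\label{sec:abs}

All groups are countable and discrete, tensor products are minimal, and our reference for Fell bundles is \cite{Exel}. A \textit{crossed product functor} $\mu$ for $G$ assigns to each $G$-algebra $A$ a completion $A\rtimes_\mu G$ of $C_c(G,A)$ lying between the full and reduced ones, functorially for equivariant *-homomorphisms. It is \textit{exact} if it preserves short exact sequences. It is \textit{Morita compatible} if, for $v$ the infinite multiple of the regular representation $\lambda$, the formula $(a\otimes T)u_t\mapsto au_t\otimes Tv_t$ defines an isomorphism
\begin{equation}\label{equ:untwist}
(A\otimes\bK(\cH))\rtimes_{\mu}G\cong (A\rtimes_\mu G)\otimes \bK(\cH),
\end{equation}
where $G$ acts on $\bK(\cH)$ by $\Ad v$. Then \eqref{equ:untwist} holds for every unitary representation $v$ on a separable space, as one sees by tensoring with $\lambda^{\oplus\infty}$ and using $v\otimes\lambda^{\oplus\infty}\cong\lambda^{\oplus\infty}$. Throughout this section and the next, $\mu$ is exact and Morita compatible.

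We extend $\mu$ to Fell bundles as in \cite{BE}. Given $\cB=\{B_t\}_{t\in G}$, its algebra of kernels $\kk(\cB)$ is the closed span in $C^*(\cB)\otimes\bK(\ell^2(G))$ of the elements $b\otimes e_{s,t}$ with $b\in B_{s^{-1}t}$. It carries the action $\mathrm{id}\otimes\Ad\lambda$, and
\begin{equation*}
j\colon C_c(\cB)\to \kk(\cB)\rtimes_\mu G,\qquad j(b)=(b\otimes e_{e,t})u_t\quad (b\in B_t),
\end{equation*}
is an injective *-homomorphism. We let $C^*_\mu(\cB)$ be the closure of its range. The same construction with the reduced functor gives $C^*_\red(\cB)$, because $j$ respects the conditional expectations. Hence $C^*_\mu(\cB)$ maps onto $C^*_\red(\cB)$.

The functor $\kk$ preserves short exact sequences of Fell bundles, since this can be checked entrywise on finite matrices. Moreover, $\kk(\cB\otimes\bK)=\kk(\cB)\otimes\bK$. So $C^*_\mu$ is a functor, it takes ideals to ideals, and $C^*_\mu(\cB\otimes \bK)=C^*_\mu(\cB)\otimes\bK$.

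If $\cB$ is the semidirect product bundle of $(A,G,\alpha)$, then $au_{s^{-1}t}\otimes e_{s,t}\mapsto\alpha_s(a)\otimes e_{s,t}$ identifies $\kk(\cB)$ with $A\otimes\bK(\ell^2(G))$. Under \eqref{equ:untwist}, $j(f)$ becomes $f\otimes e_{e,e}$. Thus $C^*_\mu(\cB)=A\rtimes_\mu G$.

Now take a homomorphism $q\colon H\to G$ and an $H$-algebra $A$, with semidirect product bundle $\cB$. Let $q_*\cB$ be the Fell bundle over $G$ whose fiber at $t$ is the closure of $C_c(q^{-1}(t),A)$ in $A\rtimes_{\max}H$. Its unit fiber is $A\rtimes_{\max}\ker q$. We define
\begin{equation*}
A\rtimes_\mu H:=C^*_\mu(q_*\cB),
\end{equation*}
which is a completion of $C_c(H,A)$. For a normal subgroup $N$ of $H$ with quotient map $p\colon H\to H/N$, we put
\begin{equation*}
A\rtimes_{N\uparrow}H:=C^*_\red(p_*\cB).
\end{equation*}
This is the algebra $C^*_{N\uparrow\cB}(\cB)$ of \cite{Ferraro}. It maps onto $A\rtimes_\red H$ and, if $N$ acts trivially on $A$, onto $A\rtimes_\red (H/N)$.

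\begin{proposition}\label{prop:abs}
For every unitary representation $\pi$ of $H$ on a separable space $\cH$, the formula $au_s\mapsto au_s\otimes\pi_s$ defines a *-homomorphism
\begin{equation*}
A\rtimes_\mu H\to M\big((A\rtimes_\mu H)\otimes\bK(\cH)\big).
\end{equation*}
\end{proposition}
\begin{proof}
The formula defines a *-homomorphism $A\rtimes_{\max}H\to(A\rtimes_{\max}H)\otimes\bB(\cH)$, which restricts to a morphism of Fell bundles $q_*\cB\to q_*\cB\otimes\bB(\cH)$. Apply $C^*_\mu$, and let the target act by multipliers on its ideal $C^*_\mu(q_*\cB\otimes\bK(\cH))=(A\rtimes_\mu H)\otimes\bK(\cH)$.
\end{proof}

\begin{corollary}\label{cor:dominates}
If $N\subset\ker q$ is normal in $H$, the identity of $C_c(H,A)$ extends to a quotient map $A\rtimes_\mu H\to A\rtimes_{N\uparrow}H$.
\end{corollary}
\begin{proof}
A faithful representation $\rho$ of $A\rtimes_\mu H$ is faithful on $A\rtimes_{\max}\ker q$, hence on the unit fiber $A\rtimes_{\max}N$ of $p_*\cB$. By Exel and Ng's absorption principle \cite{ExNg}, $\rho\otimes\lambda_{H/N}$ defines the norm of $C^*_\red(p_*\cB)$. By proposition \ref{prop:abs}, it is a representation of $A\rtimes_\mu H$.
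\end{proof}

The next proof is Cuntz's argument \cite{Cuntz}, in the form used in \cite{BEWexotic}.

\begin{corollary}\label{cor:haagerup}
If $H$ is a-T-menable and $A$ is separable, the assembly map $\Kt(H;A)\to K_*(A\rtimes_\mu H)$ is bijective.
\end{corollary}
\begin{proof}
Write $D=A\rtimes_\mu H$. By \cite{HK,Tu}, the reduced assembly map of $H$ is bijective, and $1\in KK^H(\mathbb C,\mathbb C)$ is represented by a cycle $(\cH,\pi,F)$ with $\pi$ weakly contained in $\lambda$. So it suffices to show that $K_*(D)\to K_*(A\rtimes_\red H)$ is injective.

Proposition \ref{prop:abs} turns any equivariant cycle into a cycle $(D\otimes\cH,1\otimes F)$ for $KK(D,D)$. It does the same for homotopies, because the norm of the left action can be computed at each point of $[0,1]$. The chosen cycle therefore gives the identity of $D$. Its left action factors through $A\rtimes_\red H$, since $\pi$ is weakly contained in $\lambda$. This provides a left inverse in K-theory.
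\end{proof}

\section{Direct limits}\label{sec:limits}

Let $G$ be the direct limit of a sequence $G_1\to G_2\to\cdots$, with maps $q_k\colon G_k\to G$ that need not be injective. Fix a separable $G$-algebra $A$, regard it as a $G_k$-algebra with semidirect product bundle $\cB_k$, and put
\begin{equation*}
\cC_k:=(q_k)_*\cB_k,\qquad D_k:=A\rtimes_\mu G_k=C^*_\mu(\cC_k).
\end{equation*}
By functoriality there are compatible *-homomorphisms $\phi_{kl}\colon D_k\to D_l$ and $\phi_k\colon D_k\to A\rtimes_\mu G$. The following is where exactness is essential; compare with the continuity results of \cite{BEWmin}.

\begin{proposition}\label{prop:limit}
$A\rtimes_\mu G=\varinjlim D_k$.
\end{proposition}
\begin{proof}
The ranges of the $\phi_k$ have dense union. So we need only show that $\lim_l\|\phi_{kl}(f)\|\leq\|\phi_k(f)\|$ for $f\in C_c(G_k,A)$.

Let $\cP$ be the fiberwise $\ell^\infty$-product of the $\cC_l$, and $\cI$ the ideal of null sequences. Each $t\in G$ has compatible lifts $t_l\in G_l$ for large $l$, and two such systems of lifts eventually agree. Hence $au_t\mapsto(au_{t_l})_l$ is a morphism from the semidirect product bundle of $(A,G)$ to $\cP/\cI$. It sends $\phi_k(f)$ to the class of $\tilde f:=(\phi_{kl}(f))_{l\geq k}\in C_c(\cP)$. By functoriality and exactness,
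\begin{equation*}
\|\phi_k(f)\|\geq\operatorname{dist}\big(j(\tilde f),\ \kk(\cI)\rtimes_\mu G\big).
\end{equation*}
The images of an element of $\kk(\cI)\rtimes_\mu G$ in the algebras $\kk(\cC_l)\rtimes_\mu G$ tend to zero in norm. So this distance is at least $\lim_l\|\phi_{kl}(f)\|$.
\end{proof}

On the topological side we use the description of $\Kt(G;A)$ as an equivariant homology group $H^G_*(\underline{E}G)$; see \cite{BEL}, and \cite{Kranz} for the comparison with Kasparov's picture. Induction along homomorphisms gives maps $\iota_{kl}\colon \Kt(G_k;A)\to \Kt(G_l;A)$ and $\iota_k\colon\Kt(G_k;A)\to\Kt(G;A)$. They commute with the maximal assembly maps, and hence with the assembly maps
\begin{equation*}
\as_k\colon\Kt(G_k;A)\to K_*(D_k).
\end{equation*}

Every class in $\Kt(G;A)$ lies in the range of some $\iota_k$. Indeed, the class is carried by a simplicial $G$-set $Z$ with finite stabilizers and finitely many orbits of non degenerate simplices. Such a $Z$ is specified by finitely many finite subgroups, group elements and relations among them, all of which lift to $G_k$ for large $k$. So $Z=G\times_{G_k}Z_k$, where the stabilizers of $Z_k$ inject into $G$. Then $\ker q_k$ acts freely on $Z_k$, and induction $H^{G_k}_*(Z_k)\to H^G_*(Z)$ is bijective.

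\begin{theorem}\label{thm:limits}
Let $G=\varinjlim G_k$, let $\mu$ be an exact and Morita compatible functor for $G$, and let $A$ be a separable $G$-algebra.
\begin{enumerate}
\item If the reduced assembly map of every $G_k$ with coefficients in $A$ is injective, then $\as_\mu$ is injective.
\item If every $G_k$ is a-T-menable, then $\as_\mu$ is bijective.
\end{enumerate}
\end{theorem}
\begin{proof}
In the first case each $\as_k$ is injective, by corollary \ref{cor:dominates} with $N$ trivial. In the second it is bijective, by corollary \ref{cor:haagerup}. By proposition \ref{prop:limit} and the continuity of K-theory, the same is true of the composition
\begin{equation*}
\varinjlim\Kt(G_k;A)\to\Kt(G;A)\xrightarrow{\ \as_\mu\ }K_*(A\rtimes_\mu G).
\end{equation*}
The first arrow is surjective, and both claims follow.
\end{proof}

By \cite{STY}, the first claim applies to every direct limit of groups that embed coarsely in Hilbert space. To control traces we need more information on the kernels.

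\begin{lemma}\label{lem:free kernel}
Let $N$ be a normal subgroup of $H$ which is a free group, and assume that $H/N$ satisfies the Baum--Connes conjecture with coefficients. Then $A\rtimes_{N\uparrow}H\to A\rtimes_\red H$ is bijective in K-theory for every separable $H$-algebra $A$.
\end{lemma}
\begin{proof}
Let $\cC=p_*\cB$, and let $\cC'$ be the analogous bundle over $H/N$ with fibers closed in $A\rtimes_\red H$. The map in the statement is $C^*_\red(\cC)\to C^*_\red(\cC')$. Both bundles are saturated. So, for each subgroup $Q$ of $H/N$, the map $j$ identifies $C^*_\red(\cC_Q)$ with the full corner of $\kk(\cC)\rtimes_\red Q$ cut out by $1\otimes e_{e,e}$, and likewise for $\cC'$.

If $Q$ is finite, the map between these corners is $A\rtimes_{\max}p^{-1}(Q)\to A\rtimes_\red p^{-1}(Q)$. It is bijective in K-theory by \cite{HK}, as $p^{-1}(Q)$ is virtually free. By the going-down principle \cite{CEO}, the equivariant map $\kk(\cC)\to\kk(\cC')$ then induces an isomorphism on $\Kt(H/N;\,\cdot\,)$. The hypothesis on $H/N$ turns this into an isomorphism for the K-theory of the reduced crossed products. Passing to the corners for $Q=H/N$ completes the proof.
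\end{proof}

An invariant tracial state $\tau$ of a unital algebra $A$ defines the tracial state $\sum a_tu_t\mapsto\tau(a_e)$ on all our completions. We write $\tau_*$ for the induced map on $K_0$.

\begin{theorem}\label{thm:retraction}
Assume that every $G_k$ satisfies the Baum--Connes conjecture with coefficients, and that every map $G_k\to G_l$ is surjective with free kernel. Then $\as_\mu$ has a left inverse $r$. If $A$ is unital and $\tau$ is an invariant tracial state, then
\begin{equation*}
\tau_*(x)=\tau_*\big(\as_\mu(r(x))\big)\qquad\text{for all } x\in K_0(A\rtimes_\mu G).
\end{equation*}
\end{theorem}
\begin{proof}
Let $r_k$ be the composition $K_*(D_k)\to K_*(A\rtimes_\red G_k)\cong\Kt(G_k;A)$, so that $r_k\circ\as_k=\mathrm{id}$. Take $x\in K_*(D_k)$ and put $z:=x-\as_k(r_k(x))$. This class vanishes in $K_*(A\rtimes_\red G_k)$.

Fix $l\geq k$ and let $N=\ker(G_k\to G_l)$. By corollary \ref{cor:dominates}, the maps from $D_k$ to $A\rtimes_\red G_k$ and to $A\rtimes_\red G_l$ both factor through $A\rtimes_{N\uparrow}G_k$. By lemma \ref{lem:free kernel}, $z$ already vanishes in $K_*(A\rtimes_{N\uparrow}G_k)$. Hence
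\begin{equation}\label{equ:vanishing}
(\phi_{kl})_*(z)\ \text{ vanishes in }\ K_*(A\rtimes_\red G_l)\ \text{ for all } l\geq k.
\end{equation}
This says that $r_l\circ(\phi_{kl})_*=\iota_{kl}\circ r_k$. By proposition \ref{prop:limit}, the maps $\iota_k\circ r_k$ combine into a map $r$ on $K_*(A\rtimes_\mu G)$. It is a left inverse of $\as_\mu$ because the ranges of the $\iota_k$ cover $\Kt(G;A)$.

Let $\tau_l$ and $\tau_\infty$ be the traces defined by $\tau$ on $D_l$ and $A\rtimes_\mu G$. The states $\tau_l\circ\phi_{kl}$ converge to $\tau_\infty\circ\phi_k$ on $C_c(G_k,A)$, and hence pointwise on $D_k$. Each of them kills $z$ by \eqref{equ:vanishing}, so the limit does too. This is the stated identity for $(\phi_k)_*(x)$, and every class has that form.
\end{proof}

\section{Small cancellation and free kernels}\label{sec:sc}

Let $S$ be a finite set. Let $X_1,X_2,\ldots$ be a finite or infinite sequence of finite connected graphs, with finite girths $g_m\geq12$ and with edges oriented and labelled by $S$. We assume the condition $C'(1/12)$:
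\begin{itemize}
\item the letters of $S^{\pm1}$ read on the edges leaving a vertex are distinct;
\item the label of a reduced path of length at least $g_m/12$ in $X_m$ is read on no other path in $\bigsqcup_l X_l$.
\end{itemize}
Let $\Gamma$ be the group generated by $S$ whose relations are the labels of all closed paths. Let $\Gamma_k$ be the group defined in the same way by $X_1,\ldots,X_k$. We use the following facts from \cite{Ollivier,Gruber,Osajda}.

\begin{enumerate}
\item[(S1)] Every word that is trivial in $\Gamma$ bounds a van Kampen diagram whose faces are labelled by simple cycles of the $X_m$ and whose interior arcs are pieces. Thus an interior arc of a face coming from $X_m$ is shorter than $g_m/12$.
\item[(S2)] Every label preserving map $X_m\to\Cay(\Gamma)$ is an isometric embedding. We call its image a \textit{relator} of type $m$, and write $g(X)$ for the girth of a relator $X$.
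\item[(S3)] The presentation of $\Gamma$ given by bases of the groups $\pi_1(X_m)$ is aspherical. Equivalently, $H_1(\Cay(\Gamma))=\bigoplus_X H_1(X)$, the sum being over all relators.
\item[(S4)] Each $\Gamma_k$ is hyperbolic.
\end{enumerate}
By the condition $C'(1/12)$, a relator determines its embedding, and
\begin{equation}\label{equ:overlap}
\text{relators $X,X'$ sharing a reduced path of length $\geq g(X)/12$ are equal.}
\end{equation}

Fix a base vertex $o$. The first lemma is part of Strebel's description of geodesic bigons \cite{Strebel}.

\begin{lemma}\label{lem:bigon}
Let $v$ be a vertex or the midpoint of an edge, and let $\gamma,\gamma'$ be geodesics from $o$ that arrive at $v$ from different directions. Then some relator $X$ contains a simple cycle made up of terminal segments of $\gamma$ and $\gamma'$, both longer than $5g(X)/12$, and a possibly trivial path shorter than $g(X)/12$.
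\end{lemma}
\begin{proof}
Let $u$ be the last common point of $\gamma$ and $\gamma'$ before $v$. Their parts from $u$ to $v$ form a simple closed curve, so the diagram given by (S1) is a disc. If it has only one face, the claim is clear.

Otherwise, suppress the vertices of degree two. Let $e(\Pi)$ and $i(\Pi)$ be the numbers of exterior and interior arcs of a face $\Pi$. Euler's formula gives
\begin{equation*}
\sum_\Pi\big(6-2e(\Pi)-i(\Pi)\big)=6+2\sum_w(\deg w-3)\geq6.
\end{equation*}
A face with $e=0$ has $i>12$, and one with $e\geq2$ has $i\geq e$. A face whose only exterior arc is geodesic has at least half of its boundary in the interior, so $i>6$. Hence only a face with $e=1$ whose exterior arc has $u$ or $v$ in its interior can contribute positively, and it contributes at most $3$. There must then be two such faces, one for $u$ and one for $v$, both with $i=1$.

The face at $v$ lies in a relator $X$. It is bounded by terminal segments $\alpha,\alpha'$ of $\gamma,\gamma'$ and by an arc $\beta$ shorter than $g(X)/12$. As $\alpha'$ is geodesic, $g(X)\leq|\alpha|+|\alpha'|+|\beta|\leq2(|\alpha|+|\beta|)$. So $|\alpha|>5g(X)/12$, and likewise for $\alpha'$.
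\end{proof}

We say that a vertex $v$ is \textit{deep} in a relator $X$ if some geodesic from $o$ to $v$ ends with a segment of length at least $g(X)/4$ contained in $X$.

\begin{lemma}\label{lem:deep}
A vertex is deep in at most one relator. If a relator $X$ contains $o$, then no vertex of $X$ is deep in another relator.
\end{lemma}
\begin{proof}
Let $\gamma$ witness that $v$ is deep in $X'$. We claim that every geodesic $\gamma'$ from $o$ to $v$ ends with a segment of length at least $g(X')/12$ in $X'$. This is clear if the longest common terminal segment $\sigma$ of $\gamma$ and $\gamma'$ has at least that length.

If it does not, apply lemma \ref{lem:bigon} at the initial vertex of $\sigma$ to get a relator $X''$. The part of $\gamma$ preceding $\sigma$ ends with a segment longer than $g(X')/6$ in $X'$, and with one longer than $5g(X'')/12$ in $X''$. So $X''=X'$ by \eqref{equ:overlap}, and the claim follows.

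The first assertion now follows from \eqref{equ:overlap}. So does the second, because by (S2) we can take $\gamma'$ inside $X$.
\end{proof}

\begin{proposition}\label{prop:decomposition}
The edges of $\Cay(\Gamma)$ can be partitioned into a spanning tree $T$ and sets $E_X\subset X$, one for each relator $X$, with the following properties.
\begin{enumerate}
\item Both endpoints of each edge in $E_X$ are deep in $X$.
\item Removing $E_X$ from $X$ leaves a spanning tree of $X$. If $X$ is $d$-regular with $n$ vertices, then at most $n/(d-1)$ of them are not deep in $X$.
\item The quotient of $\pi_1(\Cay(\Gamma))$ by the normal subgroup generated by the closed paths in any given family of relators is free.
\end{enumerate}
\end{proposition}
\begin{proof}
For each vertex other than $o$, choose an edge leading closer to $o$. These edges form $T$. Given an edge $\epsilon\notin T$, let $v$ be its point farthest from $o$, and call the distance from $o$ to $v$ the \textit{height} of $\epsilon$.

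We apply lemma \ref{lem:bigon} at $v$. If $v$ is the midpoint of $\epsilon$, we use geodesics arriving through the two halves of $\epsilon$. If $v$ is a vertex, we use one arriving through $\epsilon$ and one through the edge chosen at $v$. We get a relator $X$ and a cycle $c_\epsilon\subset X$, and we put $\epsilon$ in $E_X$. Claim (1) holds because $5g(X)/12-1\geq g(X)/4$.

The point $v$ is the unique point of $c_\epsilon$ farthest from $o$. Hence $c_\epsilon$ crosses $\epsilon$ once, and its other edges outside $T$ have smaller height. Now $\pi_1(\Cay(\Gamma))$ is free on the edges outside $T$. By this triangularity, the loops $c_\epsilon$, joined to $o$ along $T$, form another basis.

By (S3), the $c_\epsilon$ with $\epsilon\in E_X$ then form a basis of $H_1(X)$, so $|E_X|$ is the rank of $H_1(X)$. Induction on the height shows that the endpoints of each $\epsilon\in E_X$ can be joined in $X\setminus E_X$. Thus $X\setminus E_X$ is connected, and it is a spanning tree $T_X$ by the rank count.

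Let $U$ be the set of vertices of $X$ that are not deep in $X$. By (1), every edge of $X$ meeting $U$ lies in $T_X$, and at most $|U|$ of these edges have both endpoints in $U$. In the $d$-regular case this gives $d|U|-|U|\leq n$, which proves (2).

Finally, triangularity with respect to $T_X$ shows that the $c_\epsilon$ with $\epsilon\in E_X$ normally generate $\pi_1(X)$. So the subgroup in (3) is normally generated by part of a basis.
\end{proof}

\begin{theorem}\label{thm:monsters}
Let $G$ be a countable extension of $\Gamma$ with amenable kernel, and let $\mu$ be an exact and Morita compatible functor for $G$. Then $\as_\mu$ is split injective for every separable $G$-algebra, and the trace identity of theorem \ref{thm:retraction} holds. In particular, the canonical trace is rational on $K_0(C^*_\mu(G))$.
\end{theorem}
\begin{proof}
The group $G$ is the direct limit of the fibered products $G_k:=G\times_\Gamma\Gamma_k$. Each $G_k$ is an extension of a hyperbolic group with amenable kernel. So it satisfies the Baum--Connes conjecture with coefficients, by the theorems of Lafforgue \cite{Lafforgue} and Higson--Kasparov \cite{HK} and by permanence under extensions \cite{Oyono}.

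The kernel of $G_k\to G_l$ is isomorphic to that of $\Gamma_k\to\Gamma_l$. The latter is the quotient of $\pi_1(\Cay(\Gamma_l))$ by the closed paths in the relators of type at most $k$. It is free by proposition \ref{prop:decomposition}, applied to $\Gamma_l$. So theorem \ref{thm:retraction} applies. The last claim follows from L\"uck's theorem \cite{Luck} that the canonical trace is rational on the image of the assembly map.
\end{proof}

\section{An example}\label{sec:example}

Put $d=62$. The Ramanujan graphs of \cite{LPS} for the prime $61$ provide connected $d$-regular graphs $X_m$ with $n_m\to\infty$ vertices. Their girths tend to infinity, their diameters are at most a fixed multiple of their girths, and all their eigenvalues other than the simple eigenvalue $d$ have modulus at most $2\sqrt d$.

By Osajda's theorem \cite{Osajda}, a sufficiently sparse subsequence has a $C'(1/12)$ labelling by a finite set $S$. We pass to such a subsequence, with $g_m\geq12$ and $n_{m+1}-n_m\to\infty$, and let $\Gamma$ be the group it defines.

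\subsection{The group}

Let $\Sigma$ be the set of $d$-element subsets of $S^{\pm1}$. Take $V=\bF_2^{\,r}$, where $r$ is a large multiple of $10$, and identify $\Sigma$ with a subset of $V\setminus\{0\}$. We write $V^{X_m}$ for the space of $V$-valued functions on the vertices of $X_m$. Define $w_m\in V^{X_m}$ by letting $w_m(x)\in\Sigma$ be the set of letters read on the edges leaving $x$.

\begin{lemma}\label{lem:codes}
If $r$ is large enough, then for every $m$ there is a subspace $C_m\subset V^{X_m}$ of dimension $rn_m/10+1$, containing $w_m$, such that
\begin{enumerate}
\item each element of $C_m$ other than $w_m$ has values in $\Sigma$ at fewer than $n_m/4$ vertices;
\item each non zero linear form on $V^{X_m}$ that vanishes on $C_m$ involves more than $n_m/20$ vertices.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $n=n_m$, and choose a linear map $M\colon\bF_2^{\,rn/10}\to V^{X_m}$ uniformly at random. For $u\neq0$, both $Mu$ and $Mu+w_m$ are uniformly distributed. The probability that one of these vectors, for some $u\neq 0$, has at least $n/4$ values in $\Sigma$ is at most
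\begin{equation*}
2\cdot2^{rn/10}\cdot2^n(|\Sigma|2^{-r})^{n/4}\leq\big(4|\Sigma|^{1/4}2^{-3r/20}\big)^n.
\end{equation*}
At most $2^n2^{rn/20}$ forms involve no more than $n/20$ vertices. Each non zero one vanishes on the range of $M$ with probability $2^{-rn/10}$. So the probability that one of them does is at most $(2^{1-r/20})^n$.

For large $r$, independent of $m$, the two bounds add up to less than $1$. Take $M$ avoiding both events, and let $C_m$ be spanned by its range and $w_m$. Avoiding the first event also forces $Mu\notin\{0,w_m\}$ for $u\neq0$, which gives the dimension.
\end{proof}

For a relator $X$ of type $m$, we transport $C_m$ and $w_m$ to $C_X\subset V^X$ and $w_X\in C_X$, and write $n_X=n_m$. Then
\begin{equation*}
Y:=\{y\in V^\Gamma\colon y|_X\in C_X\text{ for every relator }X\}
\end{equation*}
is a compact abelian group, on which $\Gamma$ acts by left translations. Our group is
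\begin{equation*}
G:=\widehat Y\rtimes\Gamma.
\end{equation*}
It is finitely generated, being a quotient of the wreath product $\widehat V\wr\Gamma$. The Fourier transform identifies $C^*_\red(G)$ with $C(Y)\rtimes_\red\Gamma$. The canonical trace is the one defined by the Haar probability measure of $Y$.

\begin{lemma}\label{lem:onto}
For every relator $X$, the restriction map $Y\to C_X$ is surjective.
\end{lemma}
\begin{proof}
Let $\varphi$ be a linear form on $V^X$ that vanishes on the image of $Y$. We must show that $\varphi\in C_X^\perp$. By duality, the annihilator of $Y$ is the sum of the spaces $C_{X'}^\perp$. So
\begin{equation*}
\varphi=\varphi_X+\sum_{X'\in\cF}\varphi_{X'},
\end{equation*}
where $\varphi_X\in C_X^\perp$, $\cF$ is a finite set of relators other than $X$, and $0\neq\varphi_{X'}\in C_{X'}^\perp$.

Choose the base vertex $o$ in $X$. By lemma \ref{lem:codes} and proposition \ref{prop:decomposition}, each $\varphi_{X'}$ with $X'\in\cF$ involves at least $(\frac1{20}-\frac1{61})n_{X'}$ vertices that are deep in $X'$. By lemma \ref{lem:deep}, these vertices lie outside $X$, and they are different for different $X'$. Each of them must cancel in the sum. It therefore belongs to another member of $\cF$, in which it is not deep. Hence
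\begin{equation*}
\Big(\frac1{20}-\frac1{61}\Big)\sum_{X'\in\cF}n_{X'}\leq\frac1{61}\sum_{X'\in\cF}n_{X'},
\end{equation*}
and this forces $\cF=\emptyset$.
\end{proof}

\subsection{The projection}

Each $y\in Y$ defines a subgraph $\Theta_y$ of $\Cay(\Gamma)$ containing all the vertices. For $s\in S$, it contains the edge from $t$ to $ts$ exactly when
\begin{equation*}
y(t),\,y(ts)\in\Sigma,\qquad s\in y(t),\qquad s^{-1}\in y(ts).
\end{equation*}
All degrees in $\Theta_y$ are at most $d$. We call a relator $X$ \textit{active} for $y$ if $y|_X=w_X$. An active relator is $d$-regular and contained in $\Theta_y$, so it is a connected component of $\Theta_y$.

Let $p_s\in C(Y)$ be the indicator function of the set of those $y$ for which $\Theta_y$ contains the edge from $e$ to $s$. Put
\begin{equation*}
a:=\sum_{s\in S}(p_su_s+u_s^*p_s)\in C(Y)\rtimes_\red\Gamma.
\end{equation*}
The regular representations $\pi_y$ on $\ell^2(\Gamma)$, given by $\pi_y(f)\delta_t=f(t^{-1}y)\delta_t$ and $\pi_y(u_s)\delta_t=\delta_{ts^{-1}}$, form a faithful family. The operator $\pi_y(a)$ is the adjacency operator of $\Theta_y$.

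\begin{proposition}\label{prop:gap}
The spectrum of $a$ in $C^*_\red(G)$ is contained in $[-47,47]\cup\{62\}$. If $P$ is the spectral projection for $62$, then $\pi_y(P)$ projects onto the closed span of the indicator functions of the relators that are active for $y$.
\end{proposition}
\begin{proof}
Fix $y$. On an active relator, the adjacency operator has the constants as its eigenspace for $d$, and its other eigenvalues have modulus at most $2\sqrt d$. It remains to show that the adjacency operator of the rest of $\Theta_y$ has norm at most $47$. We split its edges according to proposition \ref{prop:decomposition}.

The edges in $T$ contribute $W+W^*$. Here $(W\xi)(v)$ is the value of $\xi$ at the parent of $v$ in $T$ if the edge between them is present, and is zero otherwise. Degrees are at most $d$, so $\|W\|\leq\sqrt d$.

The remaining edges lie in the sets $E_X$ with $X$ not active. By lemma \ref{lem:deep}, these sets have pairwise disjoint sets of endpoints, so they contribute a direct sum. For such an $X$, every edge of $\Theta_y$ in $E_X$ has both endpoints in $Z:=\{x\in X\colon y(x)\in\Sigma\}$, and $|Z|<n_X/4$ by lemma \ref{lem:codes}. If $A_X$ is the adjacency operator of $X$ and $\xi\geq0$ is supported in $Z$, then
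\begin{equation*}
\langle A_X\xi,\xi\rangle\leq\frac{d}{n_X}\Big(\sum_x\xi(x)\Big)^2+2\sqrt d\,\|\xi\|^2\leq\Big(\frac d4+2\sqrt d\Big)\|\xi\|^2.
\end{equation*}
So each summand has norm at most $d/4+2\sqrt d$. Adding the two contributions gives $d/4+4\sqrt d<47$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main}]
The point $62$ is isolated from the rest of the spectrum, so $P\in C^*_\red(G)$. Exactly $n_m$ relators of type $m$ pass through $e$. By lemma \ref{lem:onto}, each of them is active with probability $1/|C_m|$, in which case $\langle\pi_y(P)\delta_e,\delta_e\rangle=1/n_m$. At most one relator through $e$ is active for a given $y$. Therefore the trace of $P$ is
\begin{equation*}
\int_Y\langle\pi_y(P)\delta_e,\delta_e\rangle\,dy=\sum_m\frac1{|C_m|}=\sum_m2^{-rn_m/10-1}.
\end{equation*}
This binary expansion has infinitely many ones, separated by unbounded gaps, so the trace is irrational. Claim (2) is theorem \ref{thm:monsters}, because $\widehat Y$ is abelian. The last assertion follows because the quotient map preserves the trace.
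\end{proof}

\begin{corollary}
For this group $G$, no exact and Morita compatible functor has $C^*_\red(G)$ as its group algebra. The smallest exact crossed product functor for $G$ is not Morita compatible.
\end{corollary}
\begin{proof}
The first claim is immediate from theorem \ref{thm:main}. The second follows because the group algebra of the smallest exact functor is $C^*_\red(G)$ \cite{BEWmin}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Austin} T.~Austin. Rational group ring elements with kernels having irrational dimension. \textit{Proc. Lond. Math. Soc.} 107, 2013.

\bibitem{BEL} A.~Bartels, S.~Echterhoff and W.~L\"uck. Inheritance of isomorphism conjectures under colimits. In \textit{K-theory and noncommutative geometry}, Eur. Math. Soc., 2008.

\bibitem{BCH} P.~Baum, A.~Connes and N.~Higson. Classifying space for proper actions and K-theory of group C*-algebras. \textit{Contemp. Math.} 167, 1994.

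\bibitem{BGW} P.~Baum, E.~Guentner and R.~Willett. Expanders, exact crossed products, and the Baum--Connes conjecture. \textit{Ann. K-Theory} 1, 2016.

\bibitem{BE} A.~Buss and S.~Echterhoff. Maximality of dual coactions on sectional C*-algebras of Fell bundles and applications. \textit{Studia Math.} 229, 2015.

\bibitem{BEWexotic} A.~Buss, S.~Echterhoff and R.~Willett. Exotic crossed products and the Baum--Connes conjecture. \textit{J. Reine Angew. Math.} 740, 2018.

\bibitem{BEWmin} A.~Buss, S.~Echterhoff and R.~Willett. The minimal exact crossed product. \textit{Doc. Math.} 23, 2018. Erratum appended to the arXiv version.

\bibitem{CEO} J.~Chabert, S.~Echterhoff and H.~Oyono-Oyono. Going-down functors, the K\"unneth formula, and the Baum--Connes conjecture. \textit{Geom. Funct. Anal.} 14, 2004.

\bibitem{Cuntz} J.~Cuntz. K-theoretic amenability for discrete groups. \textit{J. Reine Angew. Math.} 344, 1983.

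\bibitem{DT} J.~Deng and G.~Tian. Property A and the identification of the maximal and reduced uniform Roe algebras. arXiv:2611.20074.

\bibitem{DS} W.~Dicks and T.~Schick. The spectral measure of certain elements of the complex group ring of a wreath product. \textit{Geom. Dedicata} 93, 2002.

\bibitem{Exel} R.~Exel. \textit{Partial dynamical systems, Fell bundles and applications}. Amer. Math. Soc., 2017.

\bibitem{ExNg} R.~Exel and C.-K.~Ng. Approximation property of C*-algebraic bundles. \textit{Math. Proc. Cambridge Philos. Soc.} 132, 2002.

\bibitem{Ferraro} D.~Ferraro. Cross-sectional C*-algebras associated to subgroups. arXiv preprint, 2023.

\bibitem{FLZ} B.~Fu, K.~Li and J.~Zhang. Quasi-locality and weak containment for Roe algebras. arXiv:2611.21255.

\bibitem{Gromov} M.~Gromov. Random walk in random groups. \textit{Geom. Funct. Anal.} 13, 2003.

\bibitem{Gruber} D.~Gruber. Groups with graphical $C(6)$ and $C(7)$ small cancellation presentations. \textit{Trans. Amer. Math. Soc.} 367, 2015.

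\bibitem{HK} N.~Higson and G.~Kasparov. E-theory and KK-theory for groups which act properly and isometrically on Hilbert space. \textit{Invent. Math.} 144, 2001.

\bibitem{HLS} N.~Higson, V.~Lafforgue and G.~Skandalis. Counterexamples to the Baum--Connes conjecture. \textit{Geom. Funct. Anal.} 12, 2002.

\bibitem{Kranz} J.~Kranz. An identification of the Baum--Connes and Davis--L\"uck assembly maps. \textit{M\"unster J. Math.} 14, 2021.

\bibitem{Lafforgue} V.~Lafforgue. La conjecture de Baum--Connes \`a coefficients pour les groupes hyperboliques. \textit{J. Noncommut. Geom.} 6, 2012.

\bibitem{LPS} A.~Lubotzky, R.~Phillips and P.~Sarnak. Ramanujan graphs. \textit{Combinatorica} 8, 1988.

\bibitem{Luck} W.~L\"uck. The relation between the Baum--Connes conjecture and the trace conjecture. \textit{Invent. Math.} 149, 2002.

\bibitem{Ollivier} Y.~Ollivier. On a small cancellation theorem of Gromov. \textit{Bull. Belg. Math. Soc. Simon Stevin} 13, 2006.

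\bibitem{Osajda} D.~Osajda. Small cancellation labellings of some infinite graphs and applications. \textit{Acta Math.} 225, 2020.

\bibitem{Oyono} H.~Oyono-Oyono. Baum--Connes conjecture and extensions. \textit{J. Reine Angew. Math.} 532, 2001.

\bibitem{PSZ} M.~Pichot, T.~Schick and A.~\.Zuk. Closed manifolds with transcendental $L^2$-Betti numbers. \textit{J. Lond. Math. Soc.} 92, 2015.

\bibitem{STY} G.~Skandalis, J.-L.~Tu and G.~Yu. The coarse Baum--Connes conjecture and groupoids. \textit{Topology} 41, 2002.

\bibitem{Strebel} R.~Strebel. Small cancellation groups. Appendix to \textit{Sur les groupes hyperboliques d'apr\`es Mikhael Gromov}, Birkh\"auser, 1990.

\bibitem{Tu} J.-L.~Tu. La conjecture de Baum--Connes pour les feuilletages moyennables. \textit{K-Theory} 17, 1999.

\bibitem{WY} R.~Willett and G.~Yu. Higher index theory for certain expanders and Gromov monster groups, I and II. \textit{Adv. Math.} 229, 2012.

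\end{thebibliography}
\end{document}
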